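# Matsusaka's big theorem and the boundedness of smooth Fano varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an ample divisor on a smooth projective $n$-fold $X$ in characteristic $p>0$. We prove that $m(K_X+(n+2)A)$ is very ample for all $m\ge m_n$, where $m_n$ is explicit and depends only on $n$. We deduce Matsusaka's big theorem in every characteristic, and we show that the smooth Fano varieties of each dimension form a bounded family over $\mathbb Z$. Consequently Kodaira vanishing holds on all smooth Fano $n$-folds of characteristic $p>p_0(n)$. This answers two questions recorded by Totaro.

## 1. Introduction

Varieties are integral and defined over an algebraically closed field $k$. Points are closed unless stated otherwise.

### Previous results

Kodaira vanishing fails for some smooth Fano variety in every positive characteristic. Totaro's examples have dimension $2p-1$ for $p\ge3$ [To]. In characteristic 2 there is even a smooth Fano fourfold with $H^1(\mathcal O_X)\ne0$ and no free rational curve [WW]. Totaro asked whether Fano $n$-folds, smooth or more general, satisfy Kodaira vanishing for $p\ge p_0(n)$. He related this to the "fundamental question" of whether smooth Fano $n$-folds are bounded over $\mathbb Z$.

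To my knowledge, answers were known only for $n\le3$.

* For log del Pezzo surfaces, vanishing in large characteristic is due to Cascini–Tanaka–Witaszek [CTW]. It was made effective by Arvidsson [Ar] and Arvidsson–Bernasconi–Lacini [ABL].
* Smooth Fano threefolds are classified and satisfy Kodaira vanishing in every characteristic [Ta, KT].
* Recent preprints of Liu [Li] and Jiang [Ji] treat boundedness of singular Fano threefolds in large characteristic. Jiang also proves Kawamata–Viehweg vanishing for them.

Arvidsson's theorem for surfaces of bounded index rests on Witaszek's effective very ampleness theorem [Wi]. This ingredient has been missing in higher dimension. In characteristic zero, Matsusaka's big theorem [Ma, KM] and effective very ampleness [De, Ko1] are proved using vanishing theorems.

In characteristic $p$, such results were known for surfaces [MM, Ek, DF, Wi], although Fujita's conjecture itself is false there [GZZ]. The general results in higher dimension assume that the polarization is already globally generated [Sm1, Ke, Sc], or that its Seshadri constants are large [MS]. The existence of functions $e,f$ such that $|e(n)K_X+f(n)A|$ is always free is discussed in [Ses], which reports that essentially nothing is known for $n\ge3$.

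### New results

Define integers recursively by
$$c_n=(n+3)^{n-1}a_1\cdots a_{n-1},\qquad a_n=(n+1)c_n+2,\qquad m_n=2n\,a_nc_n+2 .$$
Thus $c_1=1$, $a_1=4$ and $c_2=20$. Write $\varepsilon(L,x)$ for the Seshadri constant of $L$ at $x$.

**Theorem A (effective very ampleness).** Let $X$ be a normal projective $n$-fold in characteristic $p>0$. Let $\Delta\ge0$ be a $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier and $(X,\Delta)$ is sharply $F$-pure; for example, take $X$ smooth and $\Delta=0$. Let $L$ be a Cartier divisor such that $L$ and $L-(K_X+\Delta)$ are ample. Then:

1. $\varepsilon(L,x)\ge 1/(a_nc_n)$ for every $x\in X$;
2. $m_nL+N$ is very ample for every nef Cartier divisor $N$.

In particular, if $X$ is smooth and $A$ is ample, then $m(K_X+(n+2)A)$ is very ample for all $m\ge m_n$.

A class of smooth polarized varieties, over algebraically closed fields of arbitrary characteristic, is *bounded over $\mathbb Z$* if all its members are geometric fibres of one smooth projective polarized family whose base is of finite type over $\mathbb Z$.

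**Theorem B (Matsusaka's big theorem).** Fix $n$ and $v$. The pairs $(X,A)$ with $X$ a smooth projective $n$-fold, $A$ ample, $A^n\le v$ and $K_X\cdot A^{n-1}\le v$ are bounded over $\mathbb Z$. In particular, $mA$ is very ample for all $m\ge M(n,v)$, where $M(n,v)$ is independent of the characteristic.

For example, smooth canonically polarized varieties of given dimension and volume are bounded over $\mathbb Z$.

**Theorem C.** Smooth Fano varieties of dimension $n$, polarized by $-K_X$, are bounded over $\mathbb Z$.

**Theorem D.** For every $n$ there is $p_0(n)$ such that each smooth Fano $n$-fold $X$ of characteristic $p>p_0(n)$ has the following properties.

1. $X$ lifts to a smooth projective scheme over $W(k)$.
2. $X$ is separably rationally connected.
3. $H^j(X,\Omega^i_X(A))=0$ for every ample $A$ and all $i+j>n$. In particular, Kodaira vanishing holds, and $H^j(X,\mathcal O_X)=0$ for $j>0$.
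4. $X$ is globally $F$-regular, and $H^j(X,K_X+D)=0$ for $j>0$ and every nef and big divisor $D$.

Theorems A–C exclude no primes. The constants $M(n,v)$ and $p_0(n)$ are not made explicit. We do not settle Totaro's question for singular Fano varieties.

### The method

The main step is a lower bound for Seshadri constants. As in [EKL], we study a component $Z$ of the base locus of the sections of $mL$ that vanish to order at least $tm$ at $x$. We make $Z$ an $F$-pure centre at its generic point, construct sections on $Z$ by induction on the dimension, and lift them by Frobenius as in [Sc].

Creating the centre uses a multiple $w'L$ of the polarization, and the new point is that $w'$ need not be bounded. The lifted section has degree $O(w')$, and its order at $x$ is at least about $\max(1,tw'-n)$. So the ratio of order to degree is at least a fixed multiple of $t$, whatever $w'$ is.

## 2. Frobenius operators and jets

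In Sections 2 and 3, $k$ has characteristic $p>0$, $X$ is a projective variety of dimension $n\ge1$, and $L$ is an ample Cartier divisor. We do not assume that $X$ is normal.

For a section $s$ of a line bundle, put $\operatorname{ord}_xs=\sup\{j: s\in\mathfrak m_x^j\}$. The Seshadri constant is
$$\varepsilon(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC},$$
where $C$ runs over integral curves. If $\pi$ is the blow-up of $\mathfrak m_x$ and $E_x$ is its exceptional Cartier divisor, then $\pi^*L-tE_x$ is nef for $0\le t\le\varepsilon(L,x)$ [La, §5.1].

Suppose $s\in H^0(X,mL)$ does not vanish identically on a curve $C\ni x$. Pulling back to the normalization of $C$ gives
$$m\,(L\cdot C)\ \ge\ \operatorname{ord}_xs\cdot\operatorname{mult}_xC. \tag{2.1}$$

For a power $q$ of $p$, let $I^{[q]}$ denote the ideal generated by the $q$-th powers of the elements of $I$.

**Lemma 2.1.** For each $x\in X$ there is an integer $r\ge0$ such that
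$$\mathfrak m_x^{(n+\ell-1)q+r}\subset(\mathfrak m_x^\ell)^{[q]}$$
for all $\ell\ge1$ and all powers $q$ of $p$.

*Proof.* Since $k$ is infinite, $\mathfrak m_x\subset\mathcal O_{X,x}$ has a reduction $J=(y_1,\dots,y_n)$. So there is $r$ with $\mathfrak m_x^{i+r}\subset J^i$ for all $i$. A monomial $y^\alpha$ of degree $(n+\ell-1)q$ satisfies $\sum\lfloor\alpha_i/q\rfloor>\ell-1$. Hence it lies in $(J^\ell)^{[q]}$. ∎

**Lemma 2.2.** Let $\Sigma\subset X$ be a nonempty finite set with ideal sheaf $I$. Suppose $\varepsilon(L,x)\ge\varepsilon$ for all $x\in\Sigma$, and let $0<\gamma<\varepsilon/|\Sigma|$ be rational. Then there is $M_0$ such that
$$H^0(X,ML+N)\to H^0\big(X,\mathcal O_X(ML+N)\otimes\mathcal O_X/I^{\lfloor\gamma M\rfloor}\big)$$
is surjective for all $M\ge M_0$ and all nef Cartier divisors $N$.

*Proof.* Let $\pi:Y\to X$ be the blow-up of $I$, with exceptional divisor $E=\sum E_x$. The divisor $\pi^*L-(\varepsilon/|\Sigma|)E$ is the average of the nef divisors $\pi^*L-\varepsilon E_x$. Also $\pi^*L-tE$ is ample for small $t>0$. Hence $\pi^*L-\gamma E$ is ample.

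For large $M$, the divisor $M\pi^*L-\lfloor\gamma M\rfloor E$ is therefore a large multiple of a fixed ample divisor plus one of finitely many Cartier divisors. Fujita's vanishing theorem [Fu], which holds in all characteristics, gives
$$H^1\big(Y,\pi^*(ML+N)-\lfloor\gamma M\rfloor E\big)=0$$
for large $M$, uniformly in $N$. Since $\pi_*\mathcal O_Y(-jE)=I^j$ for $j\gg0$, the Leray spectral sequence gives $H^1(X,I^{\lfloor\gamma M\rfloor}(ML+N))=0$. ∎

**Definition.** Let $q=p^e$ with $e\ge1$, and let $w\ge0$ satisfy $w(q-1)\in\mathbb Z$. An *operator of level $q$ and weight $w$* on $(X,L)$ is an $\mathcal O_X$-linear map
$$\varphi:F^e_*\mathcal O_X(-w(q-1)L)\to\mathcal O_X ,$$
where $F$ is the absolute Frobenius.

We use four elementary properties.

* For each Cartier divisor $D$, twisting gives an additive map $\varphi:\mathcal O_X(qD-w(q-1)L)\to\mathcal O_X(D)$ with $\varphi(f^qu)=f\varphi(u)$ for local functions $f$. Its image on global sections is a $k$-subspace.
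* For $Q=q^j$, the $j$-fold iterate $\varphi_Q$ is an operator of level $Q$ and of the same weight $w$.
* The locus where $\varphi$ is surjective is open, and every iterate is surjective there.
* Call a closed subvariety $Z$ *compatible* with $\varphi$ if $\varphi$ sends local sections vanishing on $Z$ to local sections vanishing on $Z$. In that case $\varphi$ induces an operator $\bar\varphi$ on $(Z,L|_Z)$ of the same level and weight. Restriction commutes with iteration.

The next lemma is the argument of Mustață–Schwede [MS], written for operators.

**Lemma 2.3.** Let $\varphi$ be an operator of weight $w$ that is surjective at each point of a nonempty finite set $\Sigma$. Suppose $\varepsilon(L,x)\ge\varepsilon>0$ for all $x\in\Sigma$. Let $N$ be a nef Cartier divisor, and let $m,\ell\ge1$ be integers with
$$(m-w)\,\varepsilon>|\Sigma|\,(n+\ell-1).$$
Then, for all sufficiently large powers $Q$ of the level of $\varphi$, the image of
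$$\varphi_Q:H^0\big(X,(Q(m-w)+w)L+QN\big)\to H^0(X,mL+N)$$
surjects onto $\bigoplus_{x\in\Sigma}\mathcal O_X(mL+N)\otimes\mathcal O_X/\mathfrak m_x^\ell$.

*Proof.* Choose a rational $\gamma$ with $(n+\ell-1)/(m-w)<\gamma<\varepsilon/|\Sigma|$, and put $M=Q(m-w)+w$. Choose $r$ as in Lemma 2.1 for all points of $\Sigma$. For large $Q$ we have $\lfloor\gamma M\rfloor\ge(n+\ell-1)Q+r$.

Trivialize $L$ and $N$ near each point of $\Sigma$. By Lemmas 2.1 and 2.2, $H^0(X,ML+QN)$ surjects onto $\bigoplus_x\mathcal O_{X,x}/(\mathfrak m_x^\ell)^{[Q]}$. At each $x\in\Sigma$, the map $\varphi_Q$ is surjective and sends $(\mathfrak m_x^\ell)^{[Q]}$ into $\mathfrak m_x^\ell$. So it maps this direct sum onto $\bigoplus_x\mathcal O_{X,x}/\mathfrak m_x^\ell$. ∎

## 3. The lower bound for Seshadri constants

**Theorem 3.1.** Suppose $(X,L)$ has an operator $\varphi$ of weight $w\ge1$ that is surjective at $x$.

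1. If $x$ is a smooth point, then $\varepsilon(L,x)\ge1/(c_nw)$.
2. In general, $\varepsilon(L,x)\ge1/(a_nc_nw)$.

Fix $X,L,\varphi,x$ as in the theorem. For $t>0$, a *$t$-section* is a section $s\in H^0(X,mL)$, for some $m\ge1$, with $\operatorname{ord}_xs\ge tm$. A closed subvariety $Z\ni x$ is *$t$-visible* if some $t$-section does not vanish identically on $Z$. This property is preserved when $t$ decreases. By (2.1), if every curve through $x$ is $t$-visible, then $\varepsilon(L,x)\ge t$.

We first make a component of a base locus compatible with a new operator. The proof uses the splitting ideals of [AE]. A related cutting procedure appears in [CTX].

**Lemma 3.2.** Let $Z\subsetneq X$ contain $x$ and be an irreducible component of the common zero set of $t$-sections $f_1,\dots,f_l$. Then there is a constant $\beta\ge0$ with the following property. For every iterate $\varphi_q$ of $\varphi$, there are an integer $b\ge0$ and a section $h\in H^0(X,bL)$ such that:

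1. $\operatorname{ord}_xh\ge tb-\beta$;
2. $Z$ is compatible with the operator $\psi(u)=\varphi_q(hu)$, which has level $q$ and weight $w+b/(q-1)$;
3. $\bar\psi$ is surjective at the generic point of $Z$.

*Proof.* Let $(R,P)$ be the local ring of $X$ at the generic point $\eta$ of $Z$, and trivialize $L$ at $\eta$. Since $Z$ is a component of the zero set, $P^\sigma\subset(f_1,\dots,f_l)R$ for some $\sigma\ge1$. Choose $b_0\ge1$ and finitely many sections $g_j\in H^0(X,b_0L)$ that generate $P$. Put $\beta=t\sigma b_0$. These choices do not depend on $q$.

Now fix $q$ and consider the ideal
$$I=\{u\in R:\ \varphi_q(uR)\subset P\}.$$
It contains $P^{[q]}$, and hence a power of $P$. Since $x\in Z$, the map $\varphi_q$ is surjective at $\eta$, so $1\notin I$.

Choose a product $f$ of the $f_i$, with as many factors as possible, such that $f\notin I$. Repetitions and the empty product are allowed. A maximal product exists because each $f_i$ lies in $P$. By maximality $f_if\in I$ for all $i$, and so $P^\sigma f\subset I$.

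Next choose a product $g$ of the $g_j$, with as many factors as possible, such that $gf\notin I$. It has fewer than $\sigma$ factors. Put $h=gf$, a global section of some $bL$. Then
$$h\notin I,\qquad Ph\subset I .$$

The section $f$ has degree at least $b-\sigma b_0$, and its order at $x$ is at least $t$ times its degree. This gives (1).

The inclusion $Ph\subset I$ gives $\psi(P)\subset P$. On an open set meeting $Z$, a section vanishes on $Z$ exactly when its germ at $\eta$ lies in $P$. This gives (2).

Finally, $h\notin I$ says that the ideal $\psi(R)$ is not contained in $P$. So $\psi(R)=R$, which gives (3). ∎

**Proposition 3.3.** Let $1\le d<n$, and assume Theorem 3.1(1) in dimension $d$. Let $0<t\le1/w$, and let $Z\ni x$ be a subvariety of dimension $d$. If every subvariety strictly containing $Z$ is $t$-visible, then $Z$ is $\dfrac{t}{(n+3)a_d}$-visible.

*Proof.* We may assume that $Z$ is not $t$-visible. Then $Z$ is an irreducible component of the common zero set of all $t$-sections. Finitely many $t$-sections already cut out this set, so Lemma 3.2 applies.

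Take $\beta$ from Lemma 3.2, and take $r$ from Lemma 2.1 for the point $x\in X$. Fix an iterate $\varphi_q$ with
$$q\ge n+2+r+\beta. \tag{3.1}$$
Let $b,h,\psi$ be given by Lemma 3.2, and let $w'=w+b/(q-1)\ge1$ be the weight of $\psi$.

*Step 1: a section on $Z$.* Choose a smooth point $z$ of $Z$ at which $\bar\psi$ is surjective. Theorem 3.1(1), applied to $(Z,L|_Z,\bar\psi)$, gives $\varepsilon(L|_Z,z)\ge1/(c_dw')$. Put
$$m=\big\lfloor\big((d+1)c_d+1\big)w'\big\rfloor+1 .$$
Then
$$m\le a_dw',\qquad \frac{m-w'}{c_dw'}>d+1. \tag{3.2}$$

Apply Lemma 2.3 on $Z$, with $\Sigma=\{z\}$, $\ell=2$ and $N=0$. For every large power $Q$ of $q$, the image of
$$\bar\psi_Q:H^0(Z,ML|_Z)\to H^0(Z,mL|_Z),\qquad M=Q(m-w')+w',$$
has dimension at least $d+1\ge2$. Vanishing at $x$ is one linear condition. So the image contains a nonzero section $\bar s=\bar\psi_Q(\bar u)$ with $\bar s(x)=0$.

*Step 2: lifting.* As $Q$ tends to infinity, so does $M$. By Serre vanishing we may take $Q$ so large that $H^0(X,ML)\to H^0(Z,ML|_Z)$ is surjective. Lift $\bar u$ to $u$, and put
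$$s=\psi_Q(u)\in H^0(X,mL).$$
By compatibility, $s|_Z=\bar s\ne0$. Hence $\mu=\operatorname{ord}_xs$ satisfies $1\le\mu<\infty$.

*Step 3: the order at $x$.* Since $\psi_Q$ is an iterate of $\psi$, we can write $s=\varphi_q(hu')$ for some section $u'$.

Suppose that $\operatorname{ord}_xh\ge(n+\mu)q+r$. Then $h\in(\mathfrak m_x^{\mu+1})^{[q]}$ by Lemma 2.1. This forces $s\in\mathfrak m_x^{\mu+1}$, a contradiction. Therefore
$$tb-\beta\le\operatorname{ord}_xh<(n+\mu)q+r .$$
Using $tw\le1$, $\mu\ge1$ and (3.1), we obtain
$$tw'\le1+\frac{(n+\mu)q+r+\beta}{q-1}\le\mu\left(1+\frac{(n+1)q+r+\beta}{q-1}\right)\le(n+3)\mu .$$
Together with (3.2), this gives
$$\operatorname{ord}_xs\ \ge\ \frac{tw'}{n+3}\ \ge\ \frac{t}{(n+3)a_d}\,m .$$
Since $s|_Z\neq0$, the proposition follows. ∎

*Proof of Theorem 3.1.* We use induction on $n$. We first claim:

$(\ast)$ If $0<t\le1/w$ and $X$ is $t$-visible, then $\varepsilon(L,x)\ge t/c_n$.

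Put $t_n=t$, and $t_d=t_{d+1}/((n+3)a_d)$ for $1\le d<n$. By Proposition 3.3 and descending induction on $d$, every subvariety through $x$ of dimension at least $d$ is $t_d$-visible. Since $t_1=t/c_n$, the claim follows from (2.1). For $n=1$ this argument uses no induction hypothesis.

(1) Let $0<t<1/w$, so that $t<1$. We have $h^0(X,mL)=(L^n)m^n/n!+O(m^{n-1})$, and $L^n\ge1$. Vanishing to order $\lceil tm\rceil$ at the smooth point $x$ imposes at most $t^nm^n/n!+O(m^{n-1})$ conditions. So $X$ is $t$-visible. Apply $(\ast)$ and let $t$ tend to $1/w$.

(2) Choose a smooth point $z\in X$ at which $\varphi$ is surjective. By (1), $\varepsilon(L,z)\ge1/(c_nw)$. As in Step 1 above, Lemma 2.3 gives a positive integer $m\le a_nw$ with $h^0(X,mL)\ge2$. Some nonzero section of $mL$ then vanishes at $x$. So $X$ is $1/(a_nw)$-visible, and $(\ast)$ applies. ∎

## 4. Proof of Theorem A

Sharp $F$-purity at $x$ means that for some $q=p^e>1$ there is an $\mathcal O_{X,x}$-linear map
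$$\theta:F^e_*\mathcal O_X(\lceil(q-1)\Delta\rceil)_x\to\mathcal O_{X,x}\quad\text{with}\quad\theta(1)=1.$$
By iteration, such a map then exists for every positive multiple of $e$.

Duality for Frobenius gives
$$\mathcal Hom\big(F^e_*\mathcal O_X(\lceil(q-1)\Delta\rceil-(q-1)L),\ \mathcal O_X\big)\cong F^e_*\mathcal G_q,$$
where $\mathcal G_q=\mathcal O_X(\lfloor(q-1)(L-K_X-\Delta)\rfloor)$. Multiplication by a function on $\mathcal G_q$ corresponds to precomposition with multiplication by that function. Since $\Delta\ge0$, each global section of $\mathcal G_q$ gives, by restriction, an operator of weight $1$ on $(X,L)$.

For large $q$ the sheaf $\mathcal G_q$ is globally generated. Indeed, it is the twist of one of finitely many coherent sheaves by a large power of a fixed ample line bundle.

Let $x\ne y$ be points of $X$. Choose a large $e$ for which maps $\theta$ exist at both points. At $x$, after trivializing $L$, we can write $\theta=\sum_i\varphi^{(i)}(u_i\,\cdot)$ with $\varphi^{(i)}\in H^0(X,\mathcal G_q)$ and $u_i\in\mathcal O_{X,x}$. Since $\theta(1)=1$, some $\varphi^{(i)}(u_i)$ is a unit.

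Thus the sections of $\mathcal G_q$ whose operator has image in $\mathfrak m_x$ form a proper subgroup of $H^0(X,\mathcal G_q)$. The same holds for $y$. A group is not the union of two proper subgroups. So there is an operator of weight $1$ that is surjective at both $x$ and $y$.

Theorem 3.1 now gives (1). For (2), note that
$$\frac{m_n-1}{a_nc_n}>2n\ge n+1 .$$
Apply Lemma 2.3 with $(\Sigma,\ell)=(\{x,y\},1)$ and with $(\Sigma,\ell)=(\{x\},2)$. It shows that $|m_nL+N|$ is free and separates points and tangent vectors. Hence $m_nL+N$ is very ample.

Finally, let $X$ be smooth and $A$ ample. By Mori's cone theorem, which holds in every characteristic, $K_X+(n+1)A$ is nef [Ko2, III.1]. So $L=K_X+(n+2)A$ and $L-K_X$ are ample. Apply (2) with $N=(m-m_n)L$. ∎

To treat all characteristics together, we record the following consequence.

**Corollary 4.1.** Let $X$ be a smooth projective $n$-fold in any characteristic. Suppose $L$ and $L-K_X$ are ample, and $N$ is ample or zero. Then $m_nL+N$ is very ample.

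*Proof.* Only characteristic zero remains. Spread out the data over a finitely generated subring of $k$. After localizing, the hypotheses hold on all geometric fibres, and the direct image of $\mathcal O(m_nL+N)$ is locally free and commutes with base change. By Theorem A its sections embed a closed fibre. They therefore embed the fibres over a neighbourhood of that point, including the generic fibre. ∎

## 5. Proof of Theorem B

**Lemma 5.1.** Fix $n$, $d$ and a closed subscheme $Y\subset\mathbb P^r_{\mathbb Z}$. There are a scheme $S$ of finite type over $\mathbb Z$ and a closed subscheme $\mathcal X\subset Y\times S$, smooth over $S$ with geometrically integral $n$-dimensional fibres, with the following property. For every algebraically closed field $k$, each smooth $n$-dimensional closed subvariety of $Y_k$ of degree at most $d$ is the fibre over a $k$-point of $S$.

*Proof.* A smooth subvariety of $\mathbb P^r_k$ of degree at most $d$ is cut out as a scheme by forms of degree $d$. This is proved, in any characteristic, by taking cones over general projections [Mu, §1]. So each subvariety in question is a fibre of the universal zero scheme in $Y$ of $\binom{r+d}{r}$ forms of degree $d$.

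The base of this family is an affine space over $\mathbb Z$. Stratify it so that the family becomes flat. Then keep the open part of each stratum where the fibres are smooth, geometrically integral and of dimension $n$. ∎

Let $(X,A)$ be as in Theorem B. Put
$$H_1=m_n(K_X+(n+2)A),\qquad H_2=H_1+A,\qquad H=H_1+H_2 .$$
By Corollary 4.1, both $H_1$ and $H_2$ are very ample. We have
$$H\cdot A^{n-1}\le v':=(2m_n(n+3)+1)v .$$
The Khovanskii–Teissier inequality [La, §1.6], valid in all characteristics, gives $(H^n)(A^n)^{n-1}\le(H\cdot A^{n-1})^n$. Hence $H_i^n\le H^n\le d:=\lceil v'\rceil^n$.

The degree of a nondegenerate projective variety exceeds its codimension, so $h^0(X,H_i)\le d+n$. Thus $|H_1|$ and $|H_2|$ embed $X$ in $Y_k$, where $Y=\mathbb P^{d+n-1}\times\mathbb P^{d+n-1}$. Its degree under the Segre embedding is at most $d$, and $\mathcal O_X(A)=\mathcal O(-1,1)|_X$.

Apply Lemma 5.1, and replace $S$ by the open subset over which $\mathcal O(-1,1)$ is ample on the fibres. This polarized family contains every $(X,A)$. Since $S$ is Noetherian, all sufficiently large powers of its polarization are relatively very ample. ∎

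## 6. Proof of Theorem C

By Theorem B with $A=-K_X$, it suffices to bound $(-K_X)^n$. We use the theorem of Kollár–Miyaoka–Mori on chains of rational curves, which holds in arbitrary characteristic ([KMM, Theorem 3.3]; see also [Ko2, V.2]):

> There is an integer $d_n$, depending only on $n$, such that two general points of any smooth Fano $n$-fold are joined by a connected chain of rational curves of total anticanonical degree at most $d_n$.

In characteristic zero one goes on to smooth the chain, using free curves. These need not exist in characteristic $p$ [WW]. We instead propagate multiplicities along the chain, in the spirit of Nadel [Na]. Theorem A supplies the necessary control of the cotangent bundle on every curve.

**Lemma 6.1.** Let $X$ be a smooth Fano $n$-fold, let $C\subset X$ be a rational curve, and put $\delta=-K_X\cdot C$. For $m\ge1$, $0\ne s\in H^0(X,-mK_X)$ and $x,y\in C$, we have
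$$m+\operatorname{ord}_xs\ \le\ (1+2nm_n)^{\delta}\,(m+\operatorname{ord}_ys).$$

*Proof.* By Corollary 4.1, $H=-m_nK_X$ is very ample. Hence $\Omega_X(2H)$ is globally generated, being a quotient of the restriction of $\Omega_{\mathbb P}(2)$.

Let $f:\mathbb P^1\to X$ be the normalization of $C$, and write $f^*\Omega_X=\bigoplus\mathcal O(e_i)$. Then $e_i\ge-2m_n\delta$ for all $i$, and $\sum e_i=-\delta<0$. Therefore
$$e_i\le2(n-1)m_n\delta\quad\text{for all } i. \tag{6.1}$$

Put $\mu=\operatorname{ord}_xs$ and $\nu=\min_{z\in C}\operatorname{ord}_zs$. Let $\mathcal P^j$ be the bundle of principal parts of order $j$ of $\mathcal O_X(-mK_X)$, with $\mathcal P^{-1}=0$. Its fibre at $z$ is $\mathcal O_X(-mK_X)\otimes\mathcal O_X/\mathfrak m_z^{j+1}$. In every characteristic there is an exact sequence of vector bundles
$$0\to\operatorname{Sym}^\nu\Omega_X\otimes\mathcal O_X(-mK_X)\to\mathcal P^\nu\to\mathcal P^{\nu-1}\to0 .$$
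The $(\nu-1)$-jet of $s$ vanishes at every point of $C$, and the $\nu$-jet does not. So the $\nu$-jet pulls back to a nonzero section $\tau$ of $\operatorname{Sym}^\nu(f^*\Omega_X)\otimes\mathcal O(m\delta)$.

Near $x$, the coordinates of the $\nu$-jet are obtained by applying differential operators of order at most $\nu$ (Hasse derivatives) to $s$. Such operators send $\mathfrak m_x^\mu$ into $\mathfrak m_x^{\mu-\nu}$. Hence $\tau$ vanishes to order at least $\mu-\nu$ at a point above $x$.

By (6.1), $\tau$ has a nonzero component in a line bundle of degree at most $2(n-1)m_n\delta\nu+m\delta$. Thus
$$\mu-\nu\le2(n-1)m_n\delta\nu+m\delta .$$
It follows that
$$m+\mu\le(1+2nm_n\delta)(m+\nu)\le(1+2nm_n)^\delta(m+\nu).$$
Since $\nu\le\operatorname{ord}_ys$, the lemma follows. ∎

Fix a general point $x\in X$. Given $0\ne s\in H^0(X,-mK_X)$, choose a general point $y$ with $s(y)\ne0$. Join $x$ to $y$ by a chain of total degree at most $d_n$, and apply Lemma 6.1 to each curve of the chain. This gives
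$$\operatorname{ord}_xs<Tm,\qquad\text{where } T=(1+2nm_n)^{d_n}.$$
So $H^0(X,-mK_X)$ injects into $\mathcal O_{X,x}/\mathfrak m_x^{Tm}$ for every $m\ge1$. Comparing dimensions as $m\to\infty$, we obtain
$$(-K_X)^n\le(1+2nm_n)^{nd_n}.$$
This proves Theorem C. ∎

## 7. Proof of Theorem D

By Theorem C there is a smooth projective family $\mathcal X\to S$, with $S$ of finite type over $\mathbb Z$, that contains every smooth Fano $n$-fold. After passing to an open subset of $S$, we may assume that all its geometric fibres are Fano $n$-folds.

**Parts (1) and (2).** Let $T\subset S$ be an integral closed subscheme that dominates $\operatorname{Spec}\mathbb Z$. A dense affine open subset of $T$ is smooth over $\mathbb Z$. The geometric generic fibre over $T$ is a Fano manifold of characteristic zero, so it is separably rationally connected [KMM]. This property is open in smooth proper families [Ko2, IV.3.11].

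By Noetherian induction, $S$ is therefore a finite union of integral locally closed subschemes of two kinds:

* those lying over a single prime;
* those that are affine and smooth over $\mathbb Z$, and over which all geometric fibres are separably rationally connected.

Choose $p_0\ge n$ larger than all the primes arising from strata of the first kind. If $p>p_0$, then $X$ is the fibre over a $k$-point of a stratum of the second kind. This proves (2). By smoothness the $k$-point lifts to a $W(k)$-point, which proves (1).

**Part (3).** A smooth projective $n$-fold with $p>n$ that lifts to $W_2(k)$ satisfies $H^j(X,\Omega^i_X(A))=0$ for every ample $A$ and all $i+j>n$ [DI, Corollaire 2.8]. So (3) follows from (1). Taking $i=n$ and $A=-K_X$ gives the statement about $\mathcal O_X$.

**Part (4).** We follow the method of Hara [Ha]. Put $L=-K_X$. Apply relative Serre vanishing and base change to $\mathcal X\to S$. After enlarging $p_0$, we get
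$$H^j(X,\Omega^i_X(pL))=0\quad\text{for all $i$ and all $j>0$.} \tag{7.1}$$

Let $B^i\subset Z^i\subset F_*\Omega^i_X$ be the sheaves of exact and closed forms. The Cartier operator and the differential give exact sequences
$$0\to B^i\to Z^i\to\Omega^i_X\to0,\qquad 0\to Z^{i-1}\to F_*\Omega^{i-1}_X\to B^i\to0 .$$

We claim that $H^{n+1-i}(X,B^i(L))=0$ for $0\le i\le n$. This holds for $i=0$, because $B^0=0$. Assume it for $i-1$. The first sequence and part (3) give $H^{n+2-i}(X,Z^{i-1}(L))=0$. The second sequence and (7.1) then give the claim for $i$.

For $i=n$, the claim shows that the trace map $H^0(X,(1-p)K_X)\to H^0(X,\mathcal O_X)$ is surjective. So $X$ is $F$-split, and the trace $H^0(X,(1-q)K_X)\to H^0(X,\mathcal O_X)$ is surjective for every power $q$ of $p$.

Let $G$ be an effective divisor. Since $X$ is smooth, the trace $F^e_*\mathcal O_X(K_X-G)\to\mathcal O_X(K_X)$ is surjective for some $e$. Twist it by $qL$, where $q=p^{e'}$ is large. By Serre vanishing,
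$$H^0\big(X,(1-p^eq)K_X-G\big)\to H^0\big(X,(1-q)K_X\big)$$
is surjective. Hence some section on the left has trace $1$ in $H^0(X,\mathcal O_X)$. By duality, this section splits $\mathcal O_X\to F_*^{e+e'}\mathcal O_X(G)$. Thus $X$ is globally $F$-regular.

On a globally $F$-regular projective $n$-fold, $H^i(X,-D)=0$ for all $i<n$ and every nef and big Cartier divisor $D$ [Sm2, §4]. Serre duality completes the proof. ∎
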